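\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathbf i}
\newcommand{\jj}{\mathbf j}
\newcommand{\kk}{\mathbf k}
\newcommand{\dd}{\mathfrak d}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\Cof}{\operatorname{Cof}}

\title[Unions of rational submanifolds]{Dimension of unions of rational submanifolds and restricted projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every rationally parametrized submanifold $\mathfrak S\subset\R^d$ we find the least Hausdorff dimension of a union of copies $x+t\mathfrak S$ when $(x,t)$ runs over a set of given dimension. We also find the sharp almost everywhere lower bound for $\dim_H\pi_y(A)$ for every family of linear maps $\pi_y:\R^n\to\R^m$ which is rational in $y$. In both problems linear subspaces are the only obstructions, in all dimensions and with no curvature assumption. As a consequence, curved Kakeya sets have full dimension for generic phases which are polynomial in time. The main ingredient is a covering estimate for the set where a quaternionic plurisubharmonic function has a power singularity.
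\end{abstract}

\maketitle

\section{Introduction}

Let $Y\subset\R^k$ be a nonempty open set, and let $\gamma:Y\to\R^d$, $1\le k<d$, be an immersion whose components are rational functions. Put $\mathfrak S=\gamma(Y)$. To a nonempty Borel set $F\subset\R^d\times(0,\infty)$ we associate
\[
\Gamma(F)=\bigcup_{(x,t)\in F}(x+t\mathfrak S).
\]
We ask for the least value of the Hausdorff dimension $\dim_H\Gamma(F)$ when $\dim_HF$ is given.

For the circle, the question goes back to the null sets of Besicovitch--Rado \cite{BR} and Kinney \cite{Ki} and to the theorems of Bourgain \cite{Bo} and Marstrand \cite{Ma87}. Wolff \cite{Wo} proved that $\Gamma(F)$ has positive area if $\dim_HF>1$. Spheres were treated by Mitsis \cite{Mi} and Oberlin \cite{Ob}. Ham, Ko, Lee and Oh \cite{HKLO} proved
\begin{equation}\label{additive}
\dim_H\Gamma(F)\ge\min\{d,\,k+\dim_HF\}
\end{equation}
for smooth nondegenerate curves. They pointed out that \eqref{additive} holds for any $k$ if the averages over $\mathfrak S$ satisfy a sharp local smoothing estimate. For $1<k<d-1$ little is known about such estimates (see \cite{HK}), and \eqref{additive} can fail.

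The simplest way for it to fail is that $F$ is a piece of an affine subspace. For a linear subspace $V\subset\R^{d+1}$, let
\[
r(V)=\max_{y\in Y}\dim\big(\{x+t\gamma(y):(x,t)\in V\}+D\gamma(y)\R^k\big)-k .
\]
An open piece of a translate of $V$ gives a union of dimension $k+r(V)$, and $\beta$ further dimensions of parameters add at most $\beta$. This leads to the function
\begin{equation}\label{dfun}
\dd(\alpha)=\min_V\big\{r(V)+(\alpha-\dim V)_+\big\}.
\end{equation}
Our first result says that there are no worse examples.

\begin{thm}\label{thm-main}
For every nonempty Borel set $F\subset\R^d\times(0,\infty)$,
\[
\dim_H\Gamma(F)\ge k+\dd(\dim_HF).
\]
For each $\alpha\in[0,d+1]$, equality holds for some compact $F$ of dimension $\alpha$.
\end{thm}

In particular, \eqref{additive} holds for all $F$ if and only if $r(V)=d-k$ for all $V$ of dimension $d-k$. This is an algebraic condition on the first derivatives of $\gamma$.

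\subsection*{Restricted projections}
Marstrand's projection theorem \cite{Ma54,Mat} concerns almost every linear map $\R^n\to\R^m$. The restricted projection problem \cite{JJK,FO} asks what remains true for almost every member of a smaller family. Sharp answers are known for nondegenerate curves of directions in $\R^3$ \cite{KOV,PYZ,GGGHMW}, for osculating spaces of nondegenerate curves in $\R^n$ \cite{GGW}, and for the families which govern unions of lines and planes \cite{Za,Ga}. The general case, especially for $2\le m\le n-2$, has remained open; see \cite{Li}. We settle it for all rational families.

\begin{thm}\label{thm-proj}
Let $\pi_y:\R^n\to\R^m$, $y\in Y$, be linear maps whose entries are rational functions of $y$. For subspaces $V\subset\R^n$ put $r(V)=\max_y\dim\pi_y(V)$, and define $\dd$ by \eqref{dfun}. Then, for every nonempty Borel set $A\subset\R^n$,
\[
\dim_H\pi_y(A)\ge\dd(\dim_HA)\quad\text{for almost every }y\in Y.
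\]
For each $\alpha\in[0,n]$ there is a compact $A$ of dimension $\alpha$ with $\dim_H\pi_y(A)\le\dd(\alpha)$ for all $y$.
\end{thm}

Thus, for $m\le n$, Marstrand's formula $\dim_H\pi_y(A)=\min\{m,\dim_HA\}$ holds almost everywhere for all Borel sets if and only if every $m$-dimensional subspace is mapped onto $\R^m$ by some $\pi_y$. For instance, it holds along a generic polynomial curve of matrices of degree at least $m(n-m)$ (see Section \ref{sec-ex}).

\subsection*{Variable families}
The dependence on the parameters need not be linear. Let $\Omega\subset\R^n$ be open. We say that $\Phi:\Omega\times Y\to\R^d$ is \emph{rational in $y$} if $\Phi=P/q$, where $q$ and the components of $P$ are polynomials in $y$ with coefficients in $C^\infty(\Omega)$, and $q$ has no zeros in $\Omega\times Y$. Assume that $D_y\Phi$ has rank $k$ everywhere. For $a\in\Omega$ and subspaces $V\subset\R^n$, set
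\begin{align*}
r_a(V)&=\max_{y\in Y}\dim D\Phi(a,y)(V\times\R^k)-k,\\
\dd_\Phi(\alpha)&=\min_{a,V}\big\{r_a(V)+(\alpha-\dim V)_+\big\}.
\end{align*}

\begin{thm}\label{thm-var}
Let $F\subset\Omega$ be a nonempty Borel set and $E\subset\R^d$. Suppose that for each $a\in F$ the set $\{y:\Phi(a,y)\in E\}$ has positive outer measure. Then $\dim_HE\ge k+\dd_\Phi(\dim_HF)$.
\end{thm}

We give two applications. The first extends the circle and sphere packing problems to all codimensions.

\begin{cor}\label{cor-sph}
Let $0\le j<d-k$ be an integer and $0\le\beta\le1$. The union of a nonempty Borel family of $k$-spheres in $\R^d$ of dimension at least $j(k+2)+\beta$ has dimension at least $k+j+\beta$. This is sharp.
\end{cor}

The second concerns the curves attached to a phase $x\cdot\xi+\psi(t,\xi)$. Let $\mathbb B\subset\R^m$ be the closed unit ball, and let $\mathcal P_D$ be the space of polynomials $\psi$ of degree at most $D$ in $t$ with coefficients in $C^\infty(\mathbb B)$. A \emph{$\psi$-Kakeya set} is a subset of $\R^{m+1}$ which contains, for each $\xi\in\mathbb B$, a nontrivial arc of a curve $t\mapsto(x-\nabla_\xi\psi(t,\xi),t)$.

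\begin{cor}\label{cor-kak}
Let $m\ge1$ and $D\ge m^2+m$. For an open dense set of $\psi\in\mathcal P_D$, every $\psi$-Kakeya set has Hausdorff dimension $m+1$.
\end{cor}

For generic smooth phases, bounds slightly above $(m+2)/2$ were obtained in \cite{DGGZ,GLX} for even $m$. The Kakeya conjecture for lines, proved in $\R^3$ by Wang--Zahl \cite{WZ} and in all dimensions in \cite{OAI}, gives full dimension for a dense class of families \cite{Na} and under Bourgain's condition \cite{HJ}. Those reductions need a leading coefficient which ranges over a set of positive measure. In our theorems no parameter plays this role.

\subsection*{Estimates relative to fractal measures}
The lower bounds above come from one estimate at a single scale. We write $\mathcal L^k$ or $|\cdot|$ for Lebesgue measure.

\begin{defn}
For $0<\alpha\le n$, $\mathfrak C^n(\alpha)$ is the class of Borel measures $\mu$ on $\R^n$ with $\mu(B(a,\rho))\le C_\mu\rho^\alpha$ for all $a$ and $\rho>0$.
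\end{defn}

\begin{thm}\label{thm-est}
Let $\Phi$ be as in Theorem \ref{thm-var}, $\mu\in\mathfrak C^n(\alpha)$, and $0\le s<\dd_\Phi(\alpha)$. Let $\mathcal K\subset\Omega\times Y$ be compact. There are $c,C>0$ such that
\[
(\mu\times\mathcal L^k)\big(\mathcal K\cap\Phi^{-1}(E)\big)\le C\delta^c
\]
whenever $0<\delta<1$ and $E$ is a union of at most $\delta^{-k-s}$ balls of radius $\delta$.
\end{thm}

The proof has three steps. First we reduce to families of lines in a space of large dimension; this uses the lifting of Nadjimzadah \cite{Na}. Next we show that lines with a small union lie in the singular set of a quaternionic plurisubharmonic function (Proposition \ref{propA}). The idea behind this step is due to OpenAI \cite{OAI}; see also X. Wang's exposition \cite{XW}. One solves a quaternionic Monge--Amp\`ere equation and applies the maximum principle to its energy in a three-dimensional time variable. We prove in full the periodic version that we need.

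The third step is the new one. We show that such a singular set meets a manifold of lines in a small set, unless a tangent space contains a linear obstruction (Proposition \ref{propB}). At a singular point, the function degenerates along a quaternionic subspace, and this subspace varies slowly in its own directions. We can therefore glue linear barriers, much as in Catlin's construction of plurisubharmonic functions with large Hessian \cite{Ca}, and count points by Monge--Amp\`ere mass.

\begin{rmk}
Rationality is used only in Section \ref{sec-lift}, but we do not know how to remove it. So our results contain the theorems of \cite{HKLO,GGW} only for rational curves. We also make no claim about positive measure.
\end{rmk}

\subsubsection*{Organization of the paper}
Section \ref{sec-red} reduces the lower bounds to Propositions \ref{propA} and \ref{propB}, which are proved in Sections \ref{sec-A} and \ref{sec-B}. Section \ref{sec-sharp} contains the examples for sharpness and the proofs of the corollaries. Implicit constants never depend on the scales $\delta,\rho$, on $E$, or on the functions $h,v$ below. We may always assume that $\delta$ is small. The $\delta$-neighborhood of $E$ is denoted by $E^\delta$.

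\section{Proof of Theorems \ref{thm-main}--\ref{thm-var} and \ref{thm-est}}\label{sec-red}

\subsection{Lower bounds for the dimension}
We first deduce the lower bounds from Theorem \ref{thm-est}. Note that $\dd_\Phi$ is continuous and $\dd_\Phi(0)=0$.

\begin{proof}[Proof of Theorem \ref{thm-var}]
A single $a\in F$ gives $\dim_HE\ge k$. If the theorem fails, there are $0<\alpha<\dim_HF$ and $0<s<\dd_\Phi(\alpha)$ with $\dim_HE<k+s$. Frostman's lemma gives a nonzero $\mu\in\mathfrak C^n(\alpha)$ with compact support in $F$. For each $j_0$ we can cover $E$ by $\bigcup_{j\ge j_0}E_j$, where $E_j$ is a union of at most $2^{j(k+s)}$ open balls of radius $2^{-j}$. Let $G\supset E$ be the intersection of these covers. By Theorem \ref{thm-est}, $\Phi^{-1}(G)$ is $(\mu\times\mathcal L^k)$-null. This contradicts Fubini's theorem.
\end{proof}

The lower bound in Theorem \ref{thm-main} is the case $\Phi((x,t),y)=x+t\gamma(y)$.

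\begin{proof}[Proof of the lower bound in Theorem \ref{thm-proj}]
Take $\Phi(a,y)=(y,\pi_y(a))$, so that $\dd_\Phi=\dd$. Let $0<\alpha<\dim_HA$ and $0\le s<\dd(\alpha)$, and let $\mu\in\mathfrak C^n(\alpha)$ be a probability measure with compact support in $A$. Let $\mu_y$ be its image under $\pi_y$, and fix a closed cube $Y_0\subset Y$. The set
\[
\{(y,z):y\in Y_0,\ \mu_y(B(z,\delta))\ge\delta^s\}
\]
is covered by $O(\delta^{-k-s})$ balls of radius $\delta$, since $\pi_y$ is Lipschitz in $y$. Apply Theorem \ref{thm-est} with $\delta=2^{-j}$ and the Borel--Cantelli lemma. For almost every $y\in Y_0$, we get $\mu_y(B(z,2^{-j}))<2^{-js}$ for $\mu_y$-almost every $z$ and all large $j$. Hence $\dim_H\pi_y(A)\ge s$.
\end{proof}

\subsection{Reduction to the critical case}
Theorem \ref{thm-est} follows from the next statement.

\begin{prop}\label{prop-crit}
Let $1\le m\le n$, and let $\Phi:\Omega\times Y\to\R^{m+k}$ be rational in $y$. Suppose that for each $a$ and each $m$-dimensional $V\subset\R^n$ there is $y$ such that $D\Phi(a,y)$ is invertible on $V\times\R^k$. Let $\mu\in\mathfrak C^n(\alpha)$ with $\alpha>m$, let $\sigma>0$, and let $\mathcal K\subset\Omega\times Y$ be compact. There is $c>0$ such that $(\mu\times\mathcal L^k)(\mathcal K\cap\Phi^{-1}(E))\lesssim\delta^c$ for Borel sets $E$ with $|E^\delta|\le\delta^\sigma$.
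\end{prop}

\begin{proof}[Proof of Theorem \ref{thm-est}]
Let $r=\lfloor s\rfloor+1$. Since $s<\dd_\Phi(\alpha)\le r_a(\R^n)$, we have $r\le r_a(\R^n)$ for all $a$. Let $m$ be the least integer such that $r_a(V)\ge r$ for all $a$ and all $m$-dimensional $V$. Then $r\le m\le n$. By minimality,
\[
r-1\le s<\dd_\Phi(\alpha)\le r-1+(\alpha-m+1)_+ .
\]
Thus we can choose $\beta\in(0,1)$ with $m-\alpha<\beta<r-s$. Let $\nu\in\mathfrak C^1(\beta)$ be a probability measure on a Cantor set $B\subset[0,1]$ which is covered by $O(\delta^{-\beta})$ intervals of length $\delta$.

Let $\theta=(L,\Lambda,\xi)$, where $L:\R^d\to\R^{k+r}$ and $\Lambda:\R^n\to\R^{m-r}$ are linear and $\xi\in\R^{k+m}$. Define
\[
\widetilde\Phi\big((a,x),(y,\theta)\big)=\big(\theta,\ (L\Phi(a,y),\Lambda a)+x\xi\big),\qquad x\in\R .
\]
This map is rational in $(y,\theta)$. To check the hypothesis of Proposition \ref{prop-crit}, fix $(a,x)$ and an $m$-dimensional $W\subset\R^{n+1}$. We need $(y,\theta)$ such that
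\begin{equation}\label{lin}
(\dot a,\dot x,\dot y)\mapsto\big(LD\Phi(a,y)(\dot a,\dot y),\Lambda\dot a\big)+\dot x\xi
\end{equation}
is injective on $W\times\R^k$. Choose an $m$-dimensional $V\subset\R^n$ containing $W\cap\R^n$, and $y$ such that $D\Phi(V\times\R^k)$ has dimension at least $k+r$. Choose $L$ which maps this space onto $\R^{k+r}$ and is injective on $D_y\Phi(\R^k)$. The kernel of $LD\Phi$ in $V\times\R^k$ has dimension $m-r$ and projects injectively to $V$. So, for a suitable $\Lambda$, \eqref{lin} is injective on $V\times\R^k$. If $W\ne V$, then $W\cap\R^n$ is a hyperplane of $W$, and a suitable $\xi$ takes care of the remaining direction.

We may assume that $E$ lies in a fixed ball. Let $\widetilde E$ be the set of points $(\theta,(Lz,z')+x\xi)$ with $\theta$ in the unit cube, $z\in E$, $|z'|\le C$ and $x\in B$. Counting $\delta$-balls gives $|\widetilde E^\delta|\lesssim\delta^{r-s-\beta}$. Moreover $\mu\times\nu\in\mathfrak C^{n+1}(\alpha+\beta)$ and $\alpha+\beta>m$. If $(a,y)\in\mathcal K\cap\Phi^{-1}(E)$, then $\widetilde\Phi\in\widetilde E$ for all $x\in B$ and all $\theta$ in the unit cube. Proposition \ref{prop-crit} now gives the result.
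\end{proof}

\subsection{Reduction to lines}\label{sec-lift}
From here to the end of Section \ref{sec-B}, we let $d=m+N$, where $1\le m\le n$ and $N\ge1$. Let $X_0,X_1:\Omega\times\R^N\to\R^d$ be smooth maps of $(a,b)$. We assume:
\begin{equation}\label{reg}
\begin{gathered}
\text{for each $(a,b)$ and each $m$-dimensional $V\subset\R^n$ there is $t\in\R$}\\
\text{such that $D(X_0+tX_1)(a,b)$ is invertible on $V\times\R^N$.}
\end{gathered}
\end{equation}
For $E\subset\R^d\times[0,1]$ we write $E_t\subset\R^d$ for the slice at time $t$.

\begin{prop}\label{prop-lines}
Assume \eqref{reg}. Let $\mu\in\mathfrak C^n(\alpha)$ with $\alpha>m$, let $\sigma>0$, and let $\mathcal K\subset\Omega\times\R^N$ be compact. There is $c>0$ such that
\[
(\mu\times\mathcal L^{N+1})\{(a,b,t)\in\mathcal K\times[0,1]:X_0+tX_1\in E_t\}\lesssim\delta^c
\]
for Borel sets $E$ with $|(E_t)^\delta|\le\delta^\sigma$ for all $t$.
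\end{prop}

\begin{proof}[Proof of Proposition \ref{prop-crit}]
We may assume that $E$ lies in a fixed ball. Replace $\Phi=P/q$ by $y_0(q,P)$, with a new variable $y_0$ which we integrate over $[1,2]$. Replace $E$ by $\{(x_0,x_0z):z\in E,\ |x_0|\le C\}$. The new map is $(y_0q,\Phi)$ followed by $(x_0,z)\mapsto(x_0,x_0z)$, so the hypotheses are preserved after decreasing $\sigma$. Hence we may assume that $\Phi$ is a polynomial in $y\in\R^k$.

The Jacobian of $\Phi$ on $V\times\R^k$ is a nonzero polynomial in $y$, of degree less than a fixed $M$. Let $p(t)=(t,t^M,\dots,t^{M^{k-1}})$. Distinct monomials of degree less than $M$ restrict to distinct powers of $t$ on this curve. So, for every $y$, the Jacobian does not vanish identically on $y+p(t)$. Write
\[
\Phi(a,y+p(t))=\sum_{l=0}^Dc_l(a,y)t^l,\qquad D\ge1 .
\]
Introduce $b_1,\dots,b_{D-1}\in\R^{m+k}$, and put $b=(y,b_1,\dots,b_{D-1})$, $b_0=0$ and $b_D=c_D(a,y)$. Define $X_0+tX_1=(z_1,\dots,z_D)$ by
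\[
z_l=c_{l-1}-b_{l-1}+tb_l .
\]
Then $\sum_lt^{l-1}z_l=\Phi(a,y+p(t))$, and $d=D(m+k)=m+N$.

Choose $t$ where the Jacobian is nonzero. If a vector in $V\times\R^N$ gives $\dot z=0$, then $\dot a=\dot y=0$. The equations $\dot b_{l-1}=t\dot b_l$ and $\dot b_D=0$ then give $\dot b=0$. So \eqref{reg} holds. Apply Proposition \ref{prop-lines} to the sets
\[
\widetilde E_t=\Big\{z:|z|\le C,\ \sum_lt^{l-1}z_l\in E\Big\},
\]
which satisfy $|(\widetilde E_t)^\delta|\lesssim\delta^\sigma$. Take $b$ in a large cube and change variables $y\mapsto y+p(t)$. This gives the required bound.
\end{proof}

\subsection{Quaternionic potentials}
We regard $\HH^d=\R^{4d}$ as a right vector space over the quaternions, and write $R_e\lambda=\lambda e$. Sums over $e$ run over $\{1,\ii,\jj,\kk\}$. For a real function $u$ and a matrix $A$, put
\[
Hu=\sum_eR_e^T(D^2u)R_e,\qquad A[\lambda]=\langle A\lambda,\lambda\rangle,\qquad|\nabla_\lambda u|^2=\sum_e\langle\nabla u,\lambda e\rangle^2 .
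\]
Thus $Hu[\lambda]$ is the Laplacian of $z\mapsto u(\cdot+\lambda z)$ on $\HH$. The matrix $Hu$ commutes with every $R_e$, and its trace is $4\Delta u$.

Let $\T=\HH^d/\mathbb Z^{4d}$. We call a function \emph{admissible} if it is smooth on $\T$ and invariant under translation by $\R^d\kk$. Let $\mathfrak H$ be the convex set of admissible $h$ with
\[
h\ge1,\qquad Hh\le I,\qquad\int_\T h\le C_0 ,
\]
where $C_0=C_0(d)$ is fixed in Section \ref{sec-A}. Write $h_\rho=e^{\rho^2\Delta}h$ for the heat extension.

\begin{prop}\label{propA}
Let $E$ be as in Proposition \ref{prop-lines}. Let $G$ be a set of pairs $(X_0,X_1)$ in a fixed ball of $\R^{2d}$, each satisfying $|\{t\in[0,1]:X_0+tX_1\in E_t\}|\ge\kappa$. Then there is $h\in\mathfrak H$ such that
\[
h_\delta(X_0+X_1\ii)\gtrsim\frac{\kappa^2\delta^{-\sigma/d}}{\log(1/\delta)}\quad\text{for all }(X_0,X_1)\in G .
\]
\end{prop}

\begin{prop}\label{propB}
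Assume \eqref{reg}, and put $w(a,b)=X_0(a,b)+X_1(a,b)\ii$. Let $\mu$ and $\mathcal K$ be as in Proposition \ref{prop-lines}, and let $\theta>0$. There is $c>0$ such that, for all $h\in\mathfrak H$,
\[
(\mu\times\mathcal L^N)\{(a,b)\in\mathcal K:h_\delta(w(a,b))\ge\delta^{-\theta}\}\lesssim\delta^c .
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop-lines}]
Let $\theta=\sigma/(4d)$. The lines which spend time less than $\kappa=\delta^\theta$ in $E$ contribute $O(\delta^\theta)$. By Proposition \ref{propA}, some $h\in\mathfrak H$ satisfies $h_\delta(w(a,b))\ge\delta^{-\theta}$ on all the other lines. Now apply Proposition \ref{propB}.
\end{proof}

\section{Construction of a singular potential}\label{sec-A}

In this section we prove Proposition \ref{propA}. Let $\chi(x)=c\exp(-\sqrt{1+|x|^2})$ on $\HH^d$, with $\int\chi=1$, and let $\chi_\rho=\rho^{-4d}\chi(\cdot/\rho)$. Note that $|\nabla\chi|\le\chi$ and $|\nabla^l\chi|\le C_l\chi$.

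\subsection{The Monge--Amp\`ere operator}
If a symmetric matrix $g$ commutes with the $R_e$, its eigenvalues have multiplicities divisible by four. For $g>0$ we put $\Det g=(\det g)^{1/4}$, which is the Moore determinant, and $\Cof g=(\Det g)g^{-1}$.

\begin{lem}\label{lem-cof}
Let $g=cI+Hu>0$, with $c>0$ and $u$ smooth on $\T$.
\begin{enumerate}
\item The rows of $\Cof g$ are divergence free. The derivative of $\Det g$ with respect to $u$ in the direction $\phi$ is $\operatorname{div}(\Cof g\,\nabla\phi)$.
\item $\int_\T\Det g=c^d$.
\item If $0<g_1\le g_2$ commute with the $R_e$, then $\Cof g_1\le\Cof g_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $g^{-1}$ commutes with the $R_e$, we have $\frac14\operatorname{tr}(g^{-1}H\phi)=\operatorname{tr}(g^{-1}D^2\phi)$. So (1) reduces to the identity $g^{ip}\partial_ig_{pq}=\frac14g^{ip}\partial_qg_{ip}$. Its right side is $g^{ip}\partial_{ipq}u$. With the standard basis $\mathbf e_i$ of $\R^{4d}$, its left side is
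\[
\sum_eg^{ip}D^3u[\mathbf e_i,\mathbf e_pe,\mathbf e_qe].
\]
The terms with $e\ne1$ vanish because $g^{-1}R_e$ is skew. This proves (1). For (2), differentiate $\int\Det(cI+sHu)$ in $s$.

For (3), the derivative of $\Cof$ at $g$ in a direction $g'\ge0$ is
\[
(\Det g)\,g^{-1/2}\big(\tfrac14(\operatorname{tr}B)I-B\big)g^{-1/2},\qquad B=g^{-1/2}g'g^{-1/2}.
\]
It is nonnegative because each eigenvalue of $B$ occurs at least four times.
\end{proof}

We use the following existence theorem. It is the case of a flat torus in the main theorem of \cite{Al}; the normalizing constant there equals $1$ by Lemma \ref{lem-cof}(2).

\begin{thm}[Alesker \cite{Al}]\label{thm-al}
Let $f>0$ be smooth on $\T$ with $\int f=1$. There is a smooth $u$ on $\T$ such that $I+Hu>0$ and $\Det(I+Hu)=f$.
\end{thm}

We normalize $\int u=0$. By Lemma \ref{lem-cof}(1), $u$ is unique, and by the implicit function theorem it depends smoothly on parameters in $f$. If $f$ is admissible, so is $u$. Since $\Delta u>-d$ and the Green function of $\T$ is bounded below, we have $u\le C_0-1$ for some $C_0=C_0(d)$. This fixes $C_0$, and then $C_0-u\in\mathfrak H$ for admissible $f$.

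On the convex set $\{I+Hu>0\}$ define
\[
\mathcal F(u)=\int_0^1\!\int_\T u\Det(I+sHu)\,ds .
\]
By Lemma \ref{lem-cof}(1), the one-form $\phi\mapsto\int\phi\Det(I+Hu)$ is closed. Hence it is the differential of $\mathcal F$. The \emph{energy} of $f$ is $\mathcal E=\mathcal F(u)-\int uf$, where $u$ is the solution above.

\begin{lem}\label{lem-en}
Let $h=C_0-u$. Then $\mathcal E\ge0$ and $1+\mathcal E\sim\int hf$. If $|\nabla f|\le f/\delta$, then $h\gtrsim\delta^2f^{1/d}$.
\end{lem}

\begin{proof}
Let $g_s=I+sHu$ and $q(s)=\int(\Cof g_s)[\nabla u]\ge0$. The function $\int u\Det g_s$ vanishes at $s=0$ and has derivative $-q(s)$. Therefore
\[
-\int uf=\int_0^1q(s)\,ds,\qquad\mathcal E=\int_0^1sq(s)\,ds .
\]
For $s\in[0,1]$ and $s'\in[\frac13,\frac23]$ we have $g_s\le3g_{s'}$, and so $q(s)\le3^{d-1}q(s')$. Thus the two integrals are comparable, which gives the first claim.

Fix $w_0$ and let $\beta=2h(w_0)/\delta^2$. The minimum of $h+\beta|w-w_0|^2$ on $\overline B(w_0,\delta)$ is attained at an interior point $w_1$. There $I+Hu\le(1+8\beta)I$. Hence $f(w_0)\lesssim f(w_1)\le(1+8\beta)^d$, and the second claim follows as $h\ge1$.
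\end{proof}

\subsection{Superharmonicity of the energy}
Let $\nu$ be a finitely supported probability measure on $G$. Take independent random variables $(X_0,X_1)$ with law $\nu$, $\eta$ uniform in $[0,1]^d$, and $\xi$ with density $\chi$. For $z\in\HH$, let $f(\cdot,z)$ be the density on $\T$ of
\[
W_z=X_0+X_1z+\eta\kk+\delta\xi .
\]
It is positive and admissible, it is smooth in $z$, and $|\nabla f|\le f/\delta$. Since $X_1$ is real, $f$ does not depend on the $\kk$-component of $z$. Its energy $\mathcal E(z)$ is therefore a function on $\R^3=\R+\R\ii+\R\jj$.

\begin{lem}\label{lem-sup}
$\Delta_z\mathcal E\le\mathbb E|X_1|^2$.
\end{lem}

\begin{proof}
Let $u(\cdot,z)$ be the solution and $g=I+Hu$. A subscript $e$ denotes the derivative in $z$ in the direction $e$. Since $d\mathcal F=f$ at $u$, we have $\mathcal E_e=-\int uf_e$. Hence
\[
\Delta_z\mathcal E=S-\mathbb E\,Hu(W_z)[X_1],\qquad S=-\sum_e\int u_ef_e .
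\]
It suffices to show $S\le\mathbb E\,g(W_z)[X_1]$.

We compute $S$ in two ways. Differentiating the equation gives $f_e=\operatorname{div}(fg^{-1}\nabla u_e)$, so
\[
S=\sum_e\int fg^{-1}[\nabla u_e].
\]
On the other hand, the definition of $f$ gives
\[
S=-\sum_e\mathbb E\langle\nabla u_e(W_z),X_1e\rangle=-\mathbb E\langle Z(W_z),X_1\rangle,\qquad Z=\sum_e(\nabla u_e)\bar e .
\]
Expand $\int fg^{-1}[Z]$. The diagonal terms add up to $S$. Each cross term has the form $\int\langle\nabla u_e,fg^{-1}R_\zeta\nabla u_{e'}\rangle$ with $\zeta$ imaginary. The matrix $fg^{-1}R_\zeta$ is skew and divergence free by Lemma \ref{lem-cof}(1), so the cross terms vanish. Thus $\mathbb E\,g^{-1}[Z]=S$, and the Cauchy--Schwarz inequality gives $S^2\le S\,\mathbb E\,g[X_1]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propA}]
Let $\mathcal T$ be the tube of points $z=t+\tau$ with $t\in[0,1]$, $\tau\in\R\ii+\R\jj$ and $|\tau|\le\delta$. Put $\kappa(t)=\nu\{X_0+tX_1\in E_t\}$. For $z\in\mathcal T$, the density $f$ has mass $\gtrsim\kappa(t)$ on the image in $\T$ of
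\[
\{x_0+x_1\ii+x_2\jj+x_3\kk:x_0\in(E_t)^\delta,\ |x_1|,|x_2|\le C\delta,\ x_3\in[0,1]^d\}.
\]
This set has volume $\lesssim\delta^{\sigma+2d}$. By Lemma \ref{lem-en} and H\"older's inequality,
\[
1+\mathcal E(z)\gtrsim\delta^2\int f^{1+1/d}\gtrsim\kappa(t)^2\delta^{-\sigma/d}.
\]
So the average of $1+\mathcal E$ over $\mathcal T$ is $\gtrsim\kappa^2\delta^{-\sigma/d}$.

By Lemma \ref{lem-sup}, $U=\mathcal E+C(25-|z|^2)$ is positive and superharmonic on $\{|z|\le4\}\subset\R^3$, and $U\sim1+\mathcal E$ there. Write $U$ as a nonnegative harmonic function plus a Green potential. Harnack's inequality applies to the harmonic part and to the poles $\zeta$ with $|\zeta|\ge3$. For $|\zeta|\le3$, the Green function is $\gtrsim1$ at $\ii$, and its average over $\mathcal T$ is $O(\log(1/\delta))$. Hence the average of $U$ over $\mathcal T$ is $\lesssim\log(1/\delta)\,U(\ii)$.

Put $\Theta=\kappa^2\delta^{-\sigma/d}/\log(1/\delta)$ and $h=C_0-u(\cdot,\ii)\in\mathfrak H$. By Lemma \ref{lem-en},
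\[
\int(h*\chi_\delta)(X_0+X_1\ii)\,d\nu=\int hf(\cdot,\ii)\ge c\,\Theta .
\]
Let $G'$ be a maximal $\delta$-separated subset of $G$. We have found such an $h$ for every probability measure $\nu$ on the finite set $G'$. Since $\mathfrak H$ is convex, the separation theorem gives one $h\in\mathfrak H$ with $h*\chi_\delta\ge c\Theta/2$ at all points of $G'$. The function $\tilde h=h*\chi_\delta$ belongs to $\mathfrak H$ and satisfies $|\nabla\log\tilde h|\le1/\delta$. Hence $\tilde h_\delta\gtrsim\Theta$ at all points of $G$.
\end{proof}

\section{Singular sets on a manifold of lines}\label{sec-B}

In this section we prove Proposition \ref{propB}.

\subsection{Real forms}
Let $\mathcal Q\subset\HH^d$ be a quaternionic subspace. A real subspace $B$ is a \emph{real form} of $\mathcal Q$ if $\mathcal Q=B\oplus B\zeta$ for some imaginary unit quaternion $\zeta$. We consider $C^2$ functions $U$ on $\HH^d$ such that
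\begin{equation}\label{super}
HU[\lambda]+|\nabla_\lambda U|^2\le0\quad\text{for all }\lambda .
\end{equation}
This says that $e^U$ is superharmonic on every affine quaternionic line.

\begin{lem}\label{lem-form}
Let $B$ be a real form of $\mathcal Q$.
\begin{enumerate}
\item If $U$ satisfies \eqref{super} and is invariant under translation by $B$, then it is invariant under translation by $\mathcal Q$.
\item Let $\epsilon>0$. There is a Euclidean norm $\|\cdot\|$ on $\mathcal Q$, invariant under multiplication by unit quaternions, such that the orthogonal projection $L$ onto $B^\perp$ satisfies
\[
\sum_e\|L(\lambda e)\|^2\ge(2-\epsilon/2)\|\lambda\|^2,\qquad\lambda\in\mathcal Q .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Multiplication by $\zeta$ makes $\mathcal Q$ a complex vector space. Let $\iota$ be the complex conjugation with fixed set $B$, and let $\zeta'$ be an imaginary unit orthogonal to $\zeta$. The map $x\mapsto\iota(x\zeta')$ is complex linear and invertible. If $\mathcal Q\ne0$, it has an eigenvector: $\iota(x\zeta')=x\beta$ with $\beta\ne0$. Applying $\iota$ gives $\iota(x)\bar\beta=x\zeta'$. So the line $x\HH$ is $\iota$-invariant. Passing to the quotient and repeating, we find a basis $x_1,\dots,x_q$ such that each $\mathcal Q_p=x_1\HH+\dots+x_p\HH$ is $\iota$-invariant. In particular, $\dim_\R(B\cap\mathcal Q_p)=2p$.

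(1) Suppose $U$ is invariant under $\mathcal Q_{p-1}$. The space $B+\mathcal Q_{p-1}$ meets $x_p\HH$ in a real $2$-plane. So, on each translate of $x_p\HH$, the function $e^U$ descends to a positive superharmonic function on $\R^2$. It is therefore constant, and $U$ is invariant under $\mathcal Q_p$.

(2) Put $\|\sum x_p\lambda_p\|^2=\sum M^{2p}|\lambda_p|^2$. In the coordinates $M^p\lambda_p$, the subspace $B$ converges as $M\to\infty$ to a product of real $2$-planes, one in each factor $\HH$. For such a product, $\sum_e\|L(\lambda e)\|^2=2\|\lambda\|^2$. So a large $M$ works.
\end{proof}

Fix $p_0=(a_0,b_0)\in\Omega\times\R^N$, and put $w_0=w(p_0)$ and $T=D_bw(p_0)$. By \eqref{reg}, $Dw(p_0)$ is injective. For a subspace $V\subset\R^n$, let
\[
S_V=Dw(p_0)(V\times\R^N)+\R^d\kk .
\]
We write $S_0$ and $S$ for the cases $V=0$ and $V=\R^n$.

\begin{lem}\label{lem-SV}
If $\dim V=m$, then $S_V$ is a real form of $\HH^d$.
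\end{lem}

\begin{proof}
Let $\mathbb C=\R+\R\ii$ and $B=Dw(p_0)(V\times\R^N)\subset\mathbb C^d$. For $\zeta=e^{\ii\vartheta}\jj$ we have
\[
S_V+S_V\zeta=(B+\ii e^{-\ii\vartheta}\R^d)\oplus(Be^{\ii\vartheta}+\ii\R^d)\jj .
\]
This is $\HH^d$ if $\operatorname{Re}(Be^{\ii\vartheta})=\R^d$. By \eqref{reg}, that holds when $-\tan\vartheta=t$. Finally, $\dim_\R S_V=2d$.
\end{proof}

\subsection{A covering estimate}
Let $h\in\mathfrak H$ and $0<\rho\le1$. Since $\Delta h\le d$ and $h\ge1$, we have $h_{2\rho}\le h_\rho+3d\rho^2\lesssim h_\rho$. Gaussian bounds then give $|\nabla^lh_\rho|\lesssim\rho^{-l}h_{2\rho}\lesssim\rho^{-l}h_\rho$. Hence $v=\log h_\rho$ satisfies
\begin{equation}\label{class}
|\nabla^lv|\le C_1\rho^{-l}\quad(l=1,2,3),\qquad Hv[\lambda]+|\nabla_\lambda v|^2\le|\lambda|^2 ,
\end{equation}
with $C_1=C_1(d)$. Let $\mathfrak V_\rho$ be the class of admissible $v$ satisfying \eqref{class}. It is convex and translation invariant. For $v\in\mathfrak V_\rho$ and $R\ge1$, the average
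\[
\bar v=R^{-N}\int_{[0,R]^N}v(\cdot+\rho T\beta)\,d\beta
\]
again belongs to $\mathfrak V_\rho$.

\begin{lem}\label{lem-cover}
Let $\kappa>0$ and $0<\epsilon<1$. There are a neighborhood $\mathcal O$ of $p_0$ and $R_0,\rho_0>0$ such that, for $R\ge R_0$, $\rho\le\rho_0$ and $v\in\mathfrak V_\rho$, the set
\[
\{p\in\mathcal O:-\rho^2\Delta\bar v(w(p))\ge\kappa\}
\]
is covered by $O(\rho^{-d-\epsilon d})$ balls of radius $\rho$.
\end{lem}

\begin{proof}
We attach to $v$ the matrix-valued function
\[
A=-\rho^2H(\bar v*\chi_\rho).
\]

\emph{Step 1: the possible values of $A$.}
Let $\mathfrak W$ be the set of $C^2$ functions $U$ on $\HH^d$ which satisfy \eqref{super}, are invariant under $S_0$, and have $U(0)=0$ and $-\Delta U(0)\ge\kappa$. We also require that $|\nabla U|$, $|\nabla^2U|$ and the Lipschitz constant of $\nabla^2U$ are at most $C_1$. This set is compact in $C^2_{\rm loc}$. Hence
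\[
\mathcal A=\Big\{-\int(HU)\chi:U\in\mathfrak W\Big\}
\]
is a compact set of nonnegative matrices.

We claim that, if $R$ is large and $\rho$ is small, then $A(x)$ lies in a prescribed neighborhood of $\mathcal A$ at every $x\in\HH^d$ where $-\rho^2\Delta\bar v(x)\ge\kappa$. To see this, take any sequence of such data with $R\to\infty$ and $\rho\to0$. A subsequence of $\bar v(x+\rho\,\cdot)-\bar v(x)$ converges in $C^2_{\rm loc}$ to a function $U$, and $A(x)\to-\int(HU)\chi$.

Only the invariance of $U$ under $T\R^N$ needs proof. Integrating by parts in the definition of $\bar v$ gives $|\partial_{T\beta}\nabla\bar v|\lesssim|\beta|R^{-1}\rho^{-2}$. So $\partial_{T\beta}U$ is constant. The trace of \eqref{super} is $|\nabla U|^2\le-\Delta U$. Since $\nabla U$ is bounded, the averages of $\Delta U$ over large balls tend to zero. Thus the constant is zero, $U\in\mathfrak W$, and the claim follows.

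By compactness of $\mathcal A$, it now suffices to prove the following. Each $A_0\in\mathcal A$ has a neighborhood $\mathcal U'$ such that, for some neighborhood $\mathcal O$ of $p_0$, the set
\begin{equation}\label{set}
\{p\in\mathcal O:A(w(p))\in\mathcal U'\}
\end{equation}
is covered by $O(\rho^{-d-\epsilon d})$ balls of radius $\rho$.

\emph{Step 2: a barrier.}
Let $A_0$ come from $U\in\mathfrak W$. Its kernel $\mathcal Q$ is a quaternionic subspace. For $\lambda\in\mathcal Q$ we have $HU[\lambda]\equiv0$, and so $\nabla_\lambda U\equiv0$ by \eqref{super}. Thus the nonconstant function $U$ is invariant under $\mathcal Q+S_0$.

The space $(\mathcal Q+S_0)\cap S$ equals $S_{V'}$ for some $V'$. By Lemmas \ref{lem-form}(1) and \ref{lem-SV}, $\dim V'<m$. Hence $\mathcal Q\cap S$ lies in some $S_V$ with $\dim V=m$. It follows that $(\mathcal Q\cap S)\cap(\mathcal Q\cap S)\zeta=0$ for some imaginary unit $\zeta$. So $\mathcal Q\cap S$ is contained in a real form $B$ of $\mathcal Q$.

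Take $\|\cdot\|$ and $L:\mathcal Q\to B^\perp$ from Lemma \ref{lem-form}(2). Since $L$ vanishes on $\mathcal Q\cap S$, it extends to a linear map $\HH^d\to B^\perp$ which vanishes on $S$. For small $\mathcal O$, the set $w(\mathcal O)+\R^d\kk$ is a submanifold with tangent space $S$ at $w_0$. So there is a smooth $\R^d\kk$-invariant map $\ell$, defined near $w_0+\R^d\kk$, which vanishes on this submanifold and has $D\ell(w_0)=L$. Put
\[
\omega=(\|\ell\|^2+\rho^2)^{1/2},\qquad\psi=\omega^\epsilon .
\]
With $\xi=\ell/\omega$ and the inner product of $\|\cdot\|$, we compute
\[
\frac{H\psi[\lambda]}{\epsilon\,\omega^{\epsilon-2}}=\sum_e\Big(\|D\ell(\lambda e)\|^2+\langle\ell,D^2\ell[\lambda e,\lambda e]\rangle-(2-\epsilon)\langle D\ell(\lambda e),\xi\rangle^2\Big).
\]

Regard the right side as a continuous function of the point, of $\lambda$, and of a free vector $\xi\in B^\perp$ with $\|\xi\|\le1$. For $\lambda\in\mathcal Q$ the four vectors $\lambda e$ are orthogonal and have norm $\|\lambda\|$, so $\sum_e\langle L(\lambda e),\xi\rangle^2\le\|\lambda\|^2$. Hence, at $w_0$ and for $\lambda\in\mathcal Q=\ker A_0$, the right side is at least $\frac\epsilon2\|\lambda\|^2$. By compactness, it becomes positive for all $\lambda\ne0$ after we add a large multiple of $A_0[\lambda]$. We obtain $c,C>0$, an $\R^d\kk$-invariant neighborhood $\mathcal B$ of $w_0$, and a neighborhood $\mathcal U$ of $A_0$ such that
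\begin{equation}\label{barrier}
H\psi\ge\omega^{\epsilon-2}(2cI-CA')\quad\text{on }\mathcal B,\quad\text{for all }A'\in\mathcal U,\ \rho\le1 .
\end{equation}
This includes the case $\mathcal Q=0$, where $\ell=0$.

\emph{Step 3: gluing.}
Let $P=I-H(\bar v*\chi_\rho)=I+\rho^{-2}A$. By \eqref{class}, $P\ge0$ and
\[
|\nabla_\lambda\bar v|^2*\chi_\rho\le P[\lambda],\qquad|H\bar v[\lambda]|*\chi_\rho\le P[\lambda]+|\lambda|^2 .
\]
Each entry of $A$ is the convolution of $\bar v$ with a kernel bounded by $C\chi_\rho$. Therefore, entry by entry,
\begin{equation}\label{slow}
|\nabla_\lambda A|^2+|HA[\lambda]|\lesssim P[\lambda]+|\lambda|^2 .
\end{equation}
Also $|\nabla A|\lesssim\rho^{-1}$.

Shrink $\mathcal B$ so that its translates by $\mathbb Z^{4d}$ are equal or disjoint, and extend $\omega$ and $\psi$ periodically. Choose an admissible cutoff $\vartheta_1$, supported in these translates, which equals $1$ near $w_0$. Choose $\vartheta_2\in C_0^\infty(\mathcal U)$ which equals $1$ near the closure of a smaller neighborhood $\mathcal U'$ of $A_0$. Put $\vartheta=\vartheta_1\vartheta_2(A)$. By the chain rule, \eqref{slow} also holds with $\vartheta$ in place of $A$.

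We have $\rho\le\omega\lesssim1$ and $|\nabla\psi|\lesssim\omega^{\epsilon-1}$. Hence the cross term in $H(\vartheta^2\psi)[\lambda]$ is at least
\[
-c\,\vartheta^2\omega^{\epsilon-2}|\lambda|^2-C|\nabla_\lambda\vartheta|^2 .
\]
Moreover $\omega^{\epsilon-2}A\le\omega^{\epsilon-2}\rho^2P\le CP$. Combining these bounds with \eqref{barrier} and \eqref{slow}, we get
\[
H(\vartheta^2\psi)\ge c\,\vartheta^2\omega^{\epsilon-2}I-C_2(P+I)
\]
for some constant $C_2$. So the admissible function $\Psi=\vartheta^2\psi-C_2\,\bar v*\chi_\rho$ satisfies
\[
(2C_2+1)I+H\Psi\ge(1+c\,\vartheta^2\omega^{\epsilon-2})I .
\]
Lemma \ref{lem-cof}(2) now yields
\begin{equation}\label{mass}
\int_\T\vartheta^{2d}\omega^{(\epsilon-2)d}\lesssim1 .
\end{equation}

Take $\mathcal O$ so small that $w$ is bi-Lipschitz on it and $\vartheta_1=1$ near the closure of $w(\mathcal O)$. Let $p$ belong to \eqref{set}. Then $\vartheta=1$ and $\omega\sim\rho$ on the $c'\rho$-neighborhood of $w(p)+\R^d\kk$, for a small constant $c'$. This neighborhood has volume $\sim\rho^{3d}$ in $\T$, so it contributes $\gtrsim\rho^{d+\epsilon d}$ to \eqref{mass}. For $\rho$-separated points $p$ these neighborhoods have bounded overlap. This proves the covering bound for \eqref{set}.
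\end{proof}

\subsection{Choice of scales}
To apply Lemma \ref{lem-cover}, we need scales at which a set of values of $b$ is nearly equidistributed. We find them by a standard entropy argument (cf.\ \cite{HS}).

\begin{proof}[Proof of Proposition \ref{propB}]
By compactness it suffices to work near one point $p_0$. Let $\varphi_\rho=-\rho^2\Delta\log h_\rho$. By \eqref{class}, $|\varphi_\rho|\lesssim1$ and $|\nabla\varphi_\rho|\lesssim\rho^{-1}$. We have $\partial_\rho\log h_\rho=2\rho\,\Delta h_\rho/h_\rho\ge-2\varphi_\rho/\rho$ and $h_1\lesssim1$. So, at a point where $h_\delta\ge\delta^{-\theta}$,
\[
\int_\delta^1\varphi_\rho\,\frac{d\rho}\rho\ge\frac\theta2\log\frac1\delta-C .
\]
Hence there is $\theta_1>0$ such that, at every such point,
\begin{equation}\label{rise}
\int_\delta^{\delta^{\theta_1}}\varphi_\rho\,\frac{d\rho}\rho\ge\frac\theta3\log\frac1\delta .
\end{equation}

Apply Lemma \ref{lem-cover} with $\kappa=\theta/16$ and $\epsilon$ so small that $\eta=\alpha-m-\epsilon d>0$. Fix a large integer $s$ with $2^s\ge R_0$. Then shrink $\mathcal O$ so that $2^s\sup_{\mathcal O}|D_bw-T|$ is sufficiently small compared with $\kappa$. It suffices to consider a product $\mathcal O_1\times Q_0$ with closure in $\mathcal O$, where $Q_0$ is a dyadic cube of side at most $1$.

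For $2^{-j-1}<\rho\le2^{-j}$, let $\bar\varphi_\rho(a,b)$ be the average of $\varphi_\rho(w(a,\cdot))$ over the dyadic cube of side $2^{s-j}$ containing $b$. Let
\[
Z_\rho=\{(a,b)\in\mathcal O_1\times Q_0:\bar\varphi_\rho(a,b)\ge2\kappa\}.
\]
Suppose $(a,b)\in Z_\rho$, and let $b'$ be the lower corner of that cube. By the choice of $\mathcal O$, the point $(a,b')$ lies in the set of Lemma \ref{lem-cover} for $v=\log h_\rho$ and $R=2^{s-j}/\rho$. Consequently, for small $\rho$,
\begin{equation}\label{Z}
(\mu\times\mathcal L^N)(Z_\rho)\lesssim\rho^{-d-\epsilon d}\rho^{\alpha+N}=\rho^\eta .
\end{equation}

Let $G_a=\{b\in Q_0:h_\delta(w(a,b))\ge\delta^{-\theta}\}$, and let $c>0$ be small. The points $a$ with $|G_a|<\delta^c$ contribute $O(\delta^c)$. Fix $a$ with $|G_a|\ge\delta^c$. Let $f=\mathbf 1_{G_a}/|G_a|$, and let $f_j$ be its average on dyadic cubes of side $2^{-j}$. Below, $j$ runs over the integers corresponding to $\rho\in[\delta,\delta^{\theta_1}]$. The entropies $\int f_j\log f_j$ increase in $j$ and lie in $[0,c\log(1/\delta)]$. Pinsker's inequality therefore gives
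\[
\sum_j\|f_{j+s}-f_{j-s}\|_1^2\le4sc\log(1/\delta).
\]
Writing $\varphi_\rho$ for $\varphi_\rho(w(a,\cdot))$, we have
\[
\int\varphi_\rho f=\int\varphi_\rho f_{j+s}+O(2^{-s}),\qquad\int\varphi_\rho f_{j-s}=\int\bar\varphi_\rho f .
\]
Integrate \eqref{rise} against $f$ and use the Cauchy--Schwarz inequality in $j$. This gives
\[
\int_\delta^{\delta^{\theta_1}}\!\!\int\bar\varphi_\rho f\,db\,\frac{d\rho}\rho\ge\Big(\frac\theta3-C2^{-s}-C\sqrt{sc}\Big)\log\frac1\delta\ge\frac\theta4\log\frac1\delta ,
\]
provided $s$ was chosen large and then $c$ small. Since $\bar\varphi_\rho\lesssim1$ and $2\kappa=\theta/8$, we conclude that
\[
|G_a|\lesssim\int_\delta^{\delta^{\theta_1}}|\{b:(a,b)\in Z_\rho\}|\,\frac{d\rho}\rho .
\]
Integrating against $\mu$ and using \eqref{Z}, we see that these $a$ contribute $O(\delta^{\theta_1\eta})$.
\end{proof}

\section{Sharpness and examples}\label{sec-sharp}

We return to the notation of the introduction.

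\subsection{Sharpness of Theorems \ref{thm-main} and \ref{thm-proj}}
Let $V$ attain the minimum in \eqref{dfun}, and put $\beta=(\alpha-\dim V)_+$. Let $A_0$ be a small compact subset of $V$ of dimension $\min\{\alpha,\dim V\}$, which is a ball if $\alpha\ge\dim V$. Let $B$ be a small compact set of Hausdorff and box dimension $\beta$, lying in a subspace which meets $V$ only at $0$. Take $B=\{0\}$ if $\beta=0$. Then $\dim_H(A_0+B)=\alpha$.

For Theorem \ref{thm-proj}, take $A=A_0+B$. Since $\pi_y(A)\subset\pi_y(V)+\pi_y(B)$, we have $\dim_H\pi_y(A)\le r(V)+\beta$ for every $y$.

For Theorem \ref{thm-main}, we can take $B\subset\R^d\times\{0\}$. This is clear if $V\not\subset\R^d\times\{0\}$. Otherwise $r(V)\ge\dim V-k$, and $\dd(\alpha)\le d-k$ forces $\alpha\le d$, so again there is room for $B$. Let $F_0=(0,1)+A_0$ and $F=F_0+B$. The set $\Gamma(F_0)$ lies in the image of a rational map of rank at most $k+r(V)$. Hence $\Gamma(F)=\Gamma(F_0)+B$ has dimension at most $k+r(V)+\beta$.

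\subsection{Spheres and generic families}\label{sec-ex}

\begin{proof}[Proof of Corollary \ref{cor-sph}]
By countable stability we may work in one chart of the space of $k$-spheres. After a rotation, the spheres are parametrized by
\[
\Phi=\big(x+t\omega(y),\ \Lambda(x+t\omega(y))\big).
\]
Here $x\in\R^{k+1}$, $t>0$, the map $\Lambda:\R^{k+1}\to\R^{d-k-1}$ is affine, and $\omega:\R^k\to S^k$ is the inverse stereographic projection. Modulo the tangent space of the sphere, a variation of the parameters is represented at $\omega$ by
\[
\big(\dot x\cdot\omega+\dot t,\ \dot\Lambda(x+t\omega)\big)\in\R^{d-k}.
\]
This is an affine function of $\omega$, so its values at $k+2$ points of $S^k$ determine the variation. Hence $\dim V\le(k+2)r_a(V)$, and so $\dd_\Phi(j(k+2)+\beta)\ge j+\beta$. Now apply Theorem \ref{thm-var}.

For sharpness when $j\ge1$, take all $k$-spheres in a $\beta$-dimensional Cantor family of parallel $(k+j)$-planes. When $j=0$, take concentric spheres in $\R^{k+1}$.
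\end{proof}

For generic families we use a dimension count. Let $f$ be a nonzero polynomial on a vector space. Among the polynomial curves of degree at most $D$ in that space, those on which $f$ vanishes form a set of codimension at least $D+1$. This is because the values of a curve at $D+1$ points are independent.

Apply this to $f(\pi)=\det(\pi|_V)$, where $V$ runs over the $m(n-m)$-dimensional Grassmannian. If $D\ge m(n-m)$, then for a generic polynomial curve $\pi_t$ of degree $D$ no such determinant vanishes identically. Marstrand's formula then holds by Theorem \ref{thm-proj}.

\begin{proof}[Proof of Corollary \ref{cor-kak}]
Let $V\subset\R^{2m}$ be $m$-dimensional, with basis given by the columns of $\binom{M}{-M'}$. We claim that $f_V(B)=\det(M+BM')$ is not identically zero on symmetric matrices $B$. Otherwise choose $B$ for which $M+BM'$ has maximal rank, and nonzero vectors $v$ and $\eta$ in the kernels of this matrix and its transpose. Maximality gives $\eta^TB'M'v=0$ for all symmetric $B'$. Then $M'v=0$ and $Mv=0$, which is impossible.

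Let $\mathcal Z$ be the set of symmetric matrix polynomials $B(t)$ of degree at most $D$ such that $f_V(B(t))\equiv0$ for some $V$. It is closed and semialgebraic, of codimension at least $D+1-m^2>m$. The condition
\begin{equation}\label{gen}
\nabla_\xi^2\psi(\cdot,\xi)\notin\mathcal Z\quad\text{for all }\xi\in\mathbb B
\end{equation}
is open. It is also dense, since it holds for $\psi+\frac12\xi^TB(t)\xi$ for almost every $B$.

Under \eqref{gen}, the family $\Phi((x,\xi),t)=(x-\nabla_\xi\psi(t,\xi),t)$ with $|\xi|<1$ has $\dd_\Phi(\alpha)=\min\{m,\alpha\}$. Let $E$ be a $\psi$-Kakeya set. We may enlarge it to a $G_\delta$ set of the same dimension. The set $F$ of $(x,\xi)$ whose curve has a nontrivial arc in $E$ is then Borel. It projects onto the open unit ball, so $\dim_HF\ge m$. Theorem \ref{thm-var} gives $\dim_HE=m+1$.
\end{proof}

\end{document}
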